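\documentclass[12pt,a4paper]{report}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rem_not}[thm]{Remark/Notation}
\newenvironment{iproof}{\begin{proof}[Idea of proof]}{\end{proof}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Lk}{\mathcal{K}}
\newcommand{\Leg}{\mathcal{L}eg}
\newcommand{\Sm}{\mathcal{S}m}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\muhom}{\mu hom}
\newcommand{\tL}{\widetilde{\Lambda}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Int}{Int}

\title{Conormal tori remember families of knots}
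\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Abstract}
Taking unit conormal bundles maps the space of links in $\R^3$ to the space of Legendrian submanifolds of $S^\ast\R^3$. We prove that this map is injective on all homotopy groups based at a knot or a non-split link, and on the fundamental group based at any link. For links in $\R^3$ this answers the question of Okamoto and Poppr of when a loop of conormal lifts is contractible. As a consequence, the conormal torus of every nontrivial knot carries a free group of infinite rank, and an element of order two, of Legendrian loops that are contractible as loops of smooth tori. Following Poppr, we replace the knot by a thin torus with one co-orientation. The knot exterior then becomes a cobordism from the Legendrian to the sphere at infinity, and we show that its cohomology ring survives in Legendrian families.

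\tableofcontents

\chapter{Introduction}

\section{Families of conormal lifts}
A link $K\subset\R^3$ has a unit conormal bundle $\Lambda_K$, which is a union of Legendrian tori in the contact manifold $S^\ast\R^3$. Let $\Lk$ be the space of links in $\R^3$ and $\Leg$ the space of closed Legendrian submanifolds of $S^\ast\R^3$. Both are spaces of unparametrized, unoriented submanifolds with the $C^\infty$ topology. We obtain a map
$$c:\Lk\longrightarrow\Leg,\qquad K\longmapsto\Lambda_K.$$

The effect of $c$ on connected components has been studied in detail. L.~Ng's cord algebra, which is the Legendrian contact homology of $\Lambda_K$ in degree zero, detects the unknot \cite{Ng,CELN}. Later, V.~Shende proved with microlocal sheaves that the Legendrian isotopy class of $\Lambda_K$ determines the knot $K$ up to mirror image \cite{She}. A proof with holomorphic curves was given in \cite{ENS}.

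Much less is known about families. Non-contractible loops of Legendrian submanifolds were found by K\'alm\'an \cite{Kal}, by Sabloff and Sullivan \cite{SS}, and by Casals and Gao \cite{CG}, among others. Recently, Y.~Okamoto and M.~Poppr \cite{OP} proposed to study the maps
\begin{equation}\label{eqn_main}
c_\ast:\pi_m(\Lk,K)\longrightarrow\pi_m(\Leg,\Lambda_K),\qquad m\geq1,
\end{equation}
and asked in particular when a loop of submanifolds has a contractible loop of conormal lifts. They proved that a loop of knots stays non-contractible if it acts nontrivially on the cord algebra over $\Z_2$. In this way they found Legendrian loops that are non-contractible, but smoothly contractible, for the square knot, its connected sums with other knots, and some of its cables. They also suggested that the method of \cite{She} should give an action of Legendrian loops on the knot group.

In a different direction, Poppr \cite{Pop} replaced the knot by the boundary of a thin tubular neighborhood and kept only one component of its unit conormal bundle. This does not change the Legendrian isotopy class. However, the Legendrian is now identified with a surface in $\R^3$, and the meridian and the longitude become curves on that surface. In \cite{Pop} this is used to construct a Morse model of the cord algebra. Families are not considered there.

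\section{Main results}
We show that the conormal lift loses no homotopy class of families of knots.

\begin{thm}\label{thm_main}
Let $K\subset\R^3$ be a link. Then the map \eqref{eqn_main} is injective for $m=1$. If $K$ is non-split, in particular if $K$ is a knot, then it is injective for every $m\geq1$.
\end{thm}

Thus a loop of links is contractible if and only if its conormal lift is contractible. For split links and $m\geq2$ we have no result.

Next, let $\Sm$ be the space of closed smooth surfaces in $S^\ast\R^3$. Let $R_t$, $t\in\R/\Z$, be the rotation of $\R^3$ by the angle $2\pi t$ about the third coordinate axis. We call the loop $(R_t\Lambda_K)_t$ the \textbf{full rotation} of $\Lambda_K$.

\begin{thm}\label{thm_smooth}
Let $K$ be any nontrivial knot. Then the kernel of
$$\pi_1(\Leg,\Lambda_K)\longrightarrow\pi_1(\Sm,\Lambda_K)$$
contains
\begin{itemize}
\item[$(i.)$] the full rotation, which has order exactly two, and
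\item[$(ii.)$] a free group of infinite rank.
\end{itemize}
\end{thm}

\begin{iproof}
Let $K$ be a nontrivial knot with group $\pi$. By theorems of Waldhausen, Hatcher and Ivanov, a loop of knots is determined by its action on $\pi$, up to one full rotation, and all higher homotopy groups of $\Lk$ come from $SO(3)$. The higher groups are easy to detect. The action on $\pi$ is detected by sheaves, along the lines suggested in \cite{OP}.

The difficulty is the full rotation. It acts trivially on $\pi$, it is smoothly contractible, and for the unknot it is contractible even in $\Leg$. Suppose that it is contractible for $K$. Then there is a family of Legendrian tori over $S^2$ in the unit cotangent bundles of the fibers of the nontrivial $\R^3$-bundle $V\rightarrow S^2$. Let $\tL$ be the total space of this family.

Here we use the thin torus $T$ of \cite{Pop}. Its exterior $X$ is a cobordism from $T\cong\Lambda_K$ to the sphere at infinity. If the Legendrian family came from a family of knots, the exteriors would form a cobordism from $\tL$ to the sphere bundle $S(V)$. In general there is no such cobordism, but there is a substitute for its cohomology ring. The constant sheaf on $X$ extends to a sheaf $G$ on $V$, and we obtain ring homomorphisms
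$$H^\ast(\tL;\Z_2)\longleftarrow\Ext^\ast(G,G)\longrightarrow H^\ast(S(V);\Z_2).$$
The incompressibility of $T$ forces $\tL\cong S^2\times T^2$, whose intersection form is even. The intersection form of $S(V)$ is odd, and the two homomorphisms turn this into a contradiction.
\end{iproof}

In the end, we remark on the origin of the ingredients. From \cite{Pop} we take the passage to the thin torus with one co-orientation (Lemma \ref{lem_torus}), but none of the Morse theory. The use of the sheaf quantization of \cite{GKS} for conormal tori is due to \cite{She}, and the description of the space of links in Lemma \ref{lem_space} is of a familiar kind, see \cite{Bud}. Our treatment of the full rotation can be seen as a Legendrian counterpart of the classical obstructions to undoing a twist along a sphere in a $3$-manifold, see \cite{Hen}.

\chapter{Links and thin tori}
In this short chapter we introduce the thin torus and collect what we need about the homotopy type of $\Lk$. All families are smooth, and we compute homotopy groups with smooth families.

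\section{Thin tori}

\begin{rem_not}
We write $S^\ast\R^3=\R^3\times S^2$ with coordinates $(q,p)$. The Reeb flow is $\phi^s(q,p)=(q+sp,p)$. Given a link $K$ and a small $\varepsilon>0$, let $N$ be the closed $\varepsilon$-neighborhood of $K$ and put
$$T:=\partial N,\qquad X:=\R^3\setminus\Int N,\qquad E:=X\cup\{\infty\}\subset S^3.$$
We call $T$ the \textbf{thin torus} of $K$, although it has one component for each component of $K$. By $\Lambda^{out}_T$ we denote the set of unit conormals of $T$ that point out of $N$. The projection $\Lambda^{out}_T\rightarrow T$ is a diffeomorphism. Throughout, $\kk:=\Z_2$, and cohomology has coefficients in $\kk$.
\end{rem_not}

\begin{lemma}[compare \cite{Pop}]\label{lem_torus}
It holds that $\phi^\varepsilon(\Lambda_K)=\Lambda_T^{out}$. Consequently, a compact family of conormal lifts $\Lambda_{K_b}$ is null-homotopic in $\Leg$ if and only if, for $\varepsilon$ small, the family $\Lambda^{out}_{T_b}$ is.
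\end{lemma}
\begin{proof}
The points of $T$ are $q+\varepsilon p$ with $(q,p)\in\Lambda_K$, and $p$ is the outward normal there. For a compact family one $\varepsilon$ works for all $b$, and $\phi^\varepsilon$ induces a homeomorphism of $\Leg$.
\end{proof}

\begin{lemma}\label{lem_cobordism}
The restriction $H^\ast(X)\rightarrow H^\ast(T)$ is injective. Moreover, some class in $H^2(X)$ is nonzero on a large sphere centered at the origin.
\end{lemma}
\begin{proof}
In degree $0$ injectivity holds because $X$ is connected. For $i\geq1$, the Mayer--Vietoris sequence of $\R^3=X\cup_TN$ gives $H^i(X)\oplus H^i(N)\cong H^i(T)$. This proves injectivity and shows that $H^2(X)\cong H^2(T)$. A large sphere is homologous to $T$ in $X$, and the second claim follows.
\end{proof}

\section{The space of links}

\begin{defn}
Let $\pi:=\pi_1(X,x_\infty)\cong\pi_1(E,\infty)$, where $x_\infty$ is a point far from $K$. Given a loop of links based at $K$, we choose $x_\infty$ outside of a ball that contains the whole loop. The exteriors form a bundle over the circle, whose fundamental group is $\pi\rtimes\langle\tau\rangle$, where $\tau$ is the constant section $x_\infty$. Conjugation by $\tau$ defines the \textbf{monodromy}
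$$\Mon:\pi_1(\Lk,K)\longrightarrow\Aut(\pi).$$
\end{defn}

The choice of $x_\infty$ does not matter, because the complement of a ball is simply connected. Let $\mathcal{D}$ be the group of orientation preserving diffeomorphisms of $S^3$ that fix $\infty$. We will use the following classical results.

\begin{thm}\label{thm_classical}
\begin{itemize}
\item[$(i.)$] \cite{Hat83} The inclusion $SO(3)\rightarrow\mathcal{D}$ is a homotopy equivalence. The component of the unknot in $\Lk$ deformation retracts to the space of round circles.
\item[$(ii.)$] \cite{Hat76,Iva,Hat83} If $M$ is an orientable Haken $3$-manifold with $\partial M\neq\emptyset$, then the components of $\Diff(M\text{ rel }\partial M)$ are contractible.
\item[$(iii.)$] \cite{Wal68,Wal67} Let $M$ be an orientable Haken $3$-manifold with incompressible boundary. An orientation preserving diffeomorphism of $M$ that is homotopic to the identity is isotopic to the identity. If $\pi_1(M)$ has nontrivial center, then $M$ is Seifert fibered.
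\item[$(iv.)$] \cite{EE} The inclusion of the translations into the identity component of $\Diff(T^2)$ is a homotopy equivalence.
\end{itemize}
\end{thm}

\begin{lemma}\label{lem_space}
Let $K$ be a non-split link other than the unknot, and let $o:SO(3)\rightarrow\Lk$ be the orbit map $R\mapsto RK$. Then $o$ is surjective on $\pi_m$ for $m\geq2$, and the kernel of $\Mon$ is the image of $\pi_1(SO(3))$.
\end{lemma}
\begin{proof}
The manifold $E$ is Haken and aspherical, and its boundary is incompressible. Let $\mathcal{G}\subset\mathcal{D}$ be the stabilizer of $K$. By isotopy extension, $\mathcal{D}$ fibers over the component of $K$ in $\Lk$ with fiber $\mathcal{G}$. Up to inversion, $\Mon$ is the composition
$$\pi_1(\Lk,K)\rightarrow\pi_0(\mathcal{G})\rightarrow\Aut(\pi).$$
By Theorem \ref{thm_classical} $(i.)$ and the long exact sequence, it is enough to show that $\mathcal{G}$ has weakly contractible components and that $\pi_0(\mathcal{G})\rightarrow\Aut(\pi)$ is injective.

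By the uniqueness of tubular neighborhoods, we may replace $\mathcal{G}$ by the subgroup of those elements that act on the disk bundle $N\rightarrow K$ by fiberwise linear isometries. Such an element is determined by its restriction to $E$. By Theorem \ref{thm_classical} $(iv.)$, the fiberwise isometries of the circle bundle $T\rightarrow K$ are homotopy equivalent to a union of components of $\Diff(T)$. So $\mathcal{G}$ is weakly equivalent to a union of components of $\Diff^+(E,\infty)$, and we prove both claims for the latter group.

Apply Theorem \ref{thm_classical} $(ii.)$ and $(iv.)$ to the fibration $\Diff(E)\rightarrow\Diff(\partial E)$. We obtain that $\pi_i(\Diff(E))=0$ for $i\geq2$. We also obtain that a loop in $\Diff(E)$ is determined by its traces in the groups $\pi_1(T_j)$, where $T_j$ are the components of $T$. The traces of all points of $E$ are freely homotopic, and each $\pi_1(T_j)$ injects into $\pi$. Hence the trace of $\infty$ defines an injection $\pi_1(\Diff(E))\rightarrow\pi$. Since $E$ is aspherical, the fibration $\Diff(E)\rightarrow\Int E$ given by evaluation at $\infty$ shows that $\pi_i(\Diff(E,\infty))=0$ for $i\geq1$.

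Finally, let $f\in\Diff^+(E,\infty)$ act trivially on $\pi$. Then $f$ is homotopic, and hence isotopic, to the identity. The trace $z$ of $\infty$ under this isotopy is central in $\pi$. If $z\neq1$, then $E$ is Seifert fibered. Since $E$ contains no Klein bottle, the base is orientable and the fibers are the orbits of a circle action. The center is then generated by the regular fiber, unless $E=T^2\times[0,1]$, where it is generated by the orbits of the $T^2$-action. In every case $z$ is the trace of a loop in $\Diff(E)$. We correct the isotopy by this loop and conclude that $f$ is isotopic to the identity relative to $\infty$.
\end{proof}

\chapter{Sheaves on the exterior of a thin torus}
The aim of this chapter is to carry local systems on $X$ along families of Legendrian submanifolds. The advantage of the thin torus appears in Lemma \ref{lem_boundary}: microlocalization along $\Lambda^{out}_T$ is just the restriction to $T$.

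\section{A bit of microlocal sheaf theory}

\begin{rem_not}
For a manifold $M$, let $D^b(M)$ be the bounded derived category of sheaves of $\kk$-vector spaces. We make no finiteness assumption on the stalks. For a properly embedded Legendrian submanifold $\Lambda\subset S^\ast M$, let $D^b_\Lambda(M)$ be the full subcategory of sheaves whose microsupport lies in the union of the zero section and the cone over $\Lambda$. Such a sheaf has locally constant cohomology away from the projection of $\Lambda$. We use the conventions of \cite{KS}, and we identify locally constant sheaves on the cone with locally constant sheaves on $\Lambda$.
\end{rem_not}

\begin{defn}
Let $(\Lambda_b)_{b\in B}$ be a family in $\Leg$, locally parametrized by $(q(x,b),p(x,b))$. Its \textbf{total Legendrian} $\tL\subset S^\ast(\R^3\times B)$ consists of the directions of the covectors
$$p\cdot dq-\sum_j\big(p\cdot\partial_{b_j}q\big)\,db_j\qquad\text{at the points }(q(x,b),b).$$
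\end{defn}

\begin{rem}
Since $p\cdot\partial_xq=0$, the submanifold $\tL$ does not depend on the parametrization. It is a fiber bundle over $B$ with fibers $\Lambda_b$, and it is the unique Legendrian whose fiberwise restrictions are the $\Lambda_b$. Hence the definition also makes sense for a family in the fibers of a Euclidean vector bundle $V\rightarrow B$ of rank $3$, and gives $\tL\subset S^\ast V$. If $\Lambda_b=\Lambda^{out}_{T_b}$, then $\tL$ is the outward unit conormal of the hypersurface $\bigcup_bT_b\times\{b\}$.
\end{rem}

\begin{thm}[{\cite[Thm 3.7, Rem 3.9, Prop 3.12]{GKS}}]\label{thm_gks}
Let $U$ be an open disk and $(\Lambda_b)$ a family in $\Leg$ that is defined on a neighborhood of the closed disk. Then for every $b\in U$ the restriction to $\R^3\times\{b\}$ is an equivalence
$$D^b_{\tL}(\R^3\times U)\longrightarrow D^b_{\Lambda_b}(\R^3).$$
\end{thm}

In \cite{GKS} the theorem is stated for contact isotopies and locally bounded complexes. Our family extends to a family of compactly supported contactomorphisms by the isotopy extension theorem. The complexes are bounded because, over the closed disk, their cohomology is locally constant outside of a compact set.

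\begin{thm}[{\cite[Sections 4.3, 4.4, 5.4, 6.4]{KS}}]\label{thm_muhom}
Let $F,G\in D^b_\Lambda(M)$, and let $\dot\varpi$ be the projection to $M$ from the complement of the zero section in $T^\ast M$.
\begin{itemize}
\item[$(i.)$] Outside of the zero section, $\muhom(G,F)$ is supported on the cone over $\Lambda$ and has locally constant cohomology there. We denote this complex on $\Lambda$ by $\mu(G,F)$. It is functorial in $F$, commutes with shifts, and is local on $M$.
\item[$(ii.)$] There is a natural morphism $\RHom(G,F)\rightarrow R\dot\varpi_\ast\muhom(G,F)$. If $G$ is cohomologically constructible, it fits into a distinguished triangle
$$\RHom(G,\kk_M)\otimes F\longrightarrow\RHom(G,F)\longrightarrow R\dot\varpi_\ast\muhom(G,F)\xrightarrow{+1}.$$
\end{itemize}
\end{thm}

\section{Local systems on the exterior}
Let $Z\subset M$ be a closed subset which is a codimension $0$ submanifold with smooth boundary. For a local system $L$ on $Z$, we denote its extension by zero by $L_Z$. It lies in $D^b_\Lambda(M)$, where $\Lambda\cong\partial Z$ consists of the unit conormals that point into $Z$, see \cite[Section 5.3]{KS}. For $Z=X$ this Legendrian is $\Lambda^{out}_T$.

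\begin{lemma}\label{lem_boundary}
It holds that $\RHom(\kk_Z,L_Z)=L_Z$ and $\mu(\kk_Z,L_Z)=L|_{\partial Z}$. Under these identifications, the morphism of Theorem \ref{thm_muhom} $(ii.)$ is the restriction from $Z$ to $\partial Z$.
\end{lemma}
\begin{proof}
The first identity holds because $L_Z$ is supported in $Z$. Since $\RHom(\kk_Z,\kk_M)=\kk_{\Int Z}$, the first arrow of the triangle is the inclusion $L_{\Int Z}\rightarrow L_Z$. So the third term is $L_{\partial Z}$. The cone over $\Lambda$ is a bundle of rays over $\partial Z$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem_propagate}
Let $(K_b)_{b\in B}$ be a family of links over a connected manifold, with thin tori $T_b$ and exteriors $X_b$. Put $X_B:=\bigcup_bX_b\times\{b\}$, and let $\tL$ be the total Legendrian of $(\Lambda^{out}_{T_b})$. Let $F\in D^b_{\tL}(\R^3\times B)$. If the restriction of $F$ to one fiber is the extension by zero of a local system on $X_b$, then $F$ is the extension by zero of a local system on $X_B$.
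\end{lemma}
\begin{proof}
Let $U\subset B$ be a small disk, and suppose that the restriction of $F$ over some $b\in U$ is $L_{X_b}$. The bundle $X_U\rightarrow U$ is trivial, so $L$ extends to a local system $L'$ on $X_U$. Both $L'_{X_U}$ and $F|_{\R^3\times U}$ lie in $D^b_{\tL}(\R^3\times U)$, and they agree over $b$. By Theorem \ref{thm_gks} they are isomorphic. Hence the set of $b$ over which $F$ has the stated form is open and closed. It follows that $F$ is concentrated in degree $0$, is supported in $X_B$, and is locally constant on $X_B$.
\end{proof}

\chapter{Detecting families}
Lemma \ref{lem_space} leaves us with three kinds of families: loops with nontrivial monodromy, the full rotation, and higher spheres in $SO(3)$. In this chapter we show that none of them becomes trivial in $\Leg$.

\section{Monodromy}

\begin{lemma}\label{lem_monodromy}
Let $K$ be any link and $x\in\pi_1(\Lk,K)$. If $c_\ast x=1$, then $\Mon(x)=\mathrm{id}$.
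\end{lemma}
\begin{proof}
Represent $x$ by a loop $(K_t)$. By Lemma \ref{lem_torus} there is a family $(\Lambda_b)$ over an open disk $U$ with the following property. Over an outer annulus $A\subset U$ it holds that $\Lambda_b=\Lambda^{out}_{T_{t(b)}}$, where $t(b)$ is the angular coordinate. Pick $b_0\in A$ with $t(b_0)=0$.

Let $L$ be the local system on $X$ given by the regular representation $\kk[\pi]$. By Theorem \ref{thm_gks}, the sheaf $L_X$ over $b_0$ extends to some $F\in D^b_{\tL}(\R^3\times U)$. By Lemma \ref{lem_propagate}, over $A$ the sheaf $F$ comes from a local system on $X_A$. This is a representation of $\pi\rtimes\langle\tau\rangle$ that restricts to the regular representation of $\pi$.

Choose $x_\infty$ outside of a ball that contains the projections of all $\Lambda_b$. Then $F$ is locally constant on the disk $\{x_\infty\}\times U$, and so $\tau$ acts trivially. Hence, for $g\in\pi$, the elements $\tau g\tau^{-1}$ and $g$ of $\pi$ act in the same way on $\kk[\pi]$. Thus they are equal.
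\end{proof}

\section{The full rotation}

\begin{thm}\label{thm_rotation}
Let $K$ be a non-split link other than the unknot. Then the full rotation of $\Lambda_K$ is not contractible in $\Leg$.
\end{thm}

\begin{proof}
Arguing by contradiction, we assume that it is contractible. By Lemma \ref{lem_torus}, so is the loop $(R_t\Lambda)_t$, where $\Lambda:=\Lambda^{out}_T$.

\bigskip
\textit{The twisted family:}

Cover $S^2$ by two open disks $U_\pm$ that intersect in an annulus $A$ with angular coordinate $t(b)$. We glue $\R^3\times U_+$ to $\R^3\times U_-$ by
$$(q,b)\longmapsto(R_{t(b)}q,b),\qquad b\in A,$$
and obtain a Euclidean vector bundle $\rho:V\rightarrow S^2$. Over $U_+$ we take the constant family $\Lambda$. In the chart over $U_-$ this family equals $R_{t(b)}\Lambda$ for $b\in A$, and by our assumption it extends over $U_-$. So we have a family of Legendrians in the fibers of $V$. Let $\tL\subset S^\ast V$ be its total Legendrian. It is a disjoint union of torus bundles $\tL_j\rightarrow S^2$, one for each component $T_j$ of $T$.

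The bundle $V$ is the sum of a trivial line bundle and a plane bundle of Euler number $\pm1$. Hence its sphere bundle $S(V)$ has a section of self-intersection $\pm1$. Let $h,f\in H^2(S(V))$ be Poincar\'e dual to this section and to a fiber. They form a basis, with $h^2\neq0$ and $f^2=0$. The classes that are nonzero on a fiber are $h$ and $h+f$, and $(h+f)^2=h^2$. We conclude that
\begin{equation}\label{eqn_odd}
a^2\neq0\quad\text{for every }a\in H^2(S(V))\text{ that is nonzero on a fiber.}
\end{equation}

\bigskip
\textit{Local systems extend over the family:}

Let $L$ be a local system on $X$. We claim that there is $F_L\in D^b_{\tL}(V)$ whose restriction over $U_+$ is the pullback $F^+$ of $L_X$ to $\R^3\times U_+$.

Pick $b_0\in A$ with $t(b_0)=0$. By Theorem \ref{thm_gks}, the sheaf $L_X$ over $b_0$ extends to a sheaf $F^-$ over $U_-$ with microsupport in $\tL$. We look at $F^-$ over $A$ in the chart of $U_+$. By Lemma \ref{lem_propagate} it comes from a local system $L'$ on $X\times A$ that extends $L$.

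Choose $x_\infty$ far away on the axis of rotation. Then $\{x_\infty\}\times A$ is the same set in both charts, and $F^-$ is locally constant on the disk $\{x_\infty\}\times U_-$. So the second factor of $\pi_1(X\times A)=\pi\times\Z$ acts trivially, and $L'$ is the pullback of $L$. Hence $F^+$ and $F^-$ are isomorphic over $A$. Let $F^0$ be this common restriction, and let $j^\pm$ and $j^0$ be the inclusions into $V$ of the parts over $U_\pm$ and $A$. The cone of the Mayer--Vietoris morphism $j^0_!F^0\rightarrow j^+_!F^+\oplus j^-_!F^-$ restricts to $F^\pm$ over $U_\pm$. This cone is the desired $F_L$.

We put $G:=F_\kk$, where $\kk$ is the trivial local system of rank one.

\bigskip
\textit{The torus bundles are trivial:}

Let $L$ be given by the regular representation of $\pi$. By Theorem \ref{thm_muhom} $(i.)$, the complex $\mu(G,F_L)$ has locally constant cohomology on $\tL$. By Lemma \ref{lem_boundary}, over $U_+$ it is the pullback of $L|_T$. Hence $L|_{T_j}$ extends to a local system on the connected manifold $\tL_j$.

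Since $T_j$ is incompressible in $E$, the group $\pi_1(T_j)$ acts faithfully on $\kk[\pi]$. Therefore $\pi_1(T_j)\rightarrow\pi_1(\tL_j)$ is injective, and the connecting homomorphism $\pi_2(S^2)\rightarrow\pi_1(T_j)$ vanishes. By Theorem \ref{thm_classical} $(iv.)$, this homomorphism classifies torus bundles over $S^2$. So $\tL_j\cong S^2\times T^2$ as a bundle. The group $H^2(S^2\times T^2)$ is spanned by the two classes pulled back from the factors, and thus
\begin{equation}\label{eqn_even}
a^2=0\quad\text{for every }a\in H^2(\tL).
\end{equation}

\bigskip
\textit{Two ring homomorphisms:}

Consider the graded ring $\mathcal{R}^\ast:=\Ext^\ast(G,G)$.

For $r$ large, $G$ has locally constant cohomology on the connected set $\{|q|>r\}\subset V$. Over $U_+$ it is the constant sheaf $\kk$ there. So $G$ is a local system of rank one on this set, and it is constant because $\kk=\Z_2$. Restriction gives a ring homomorphism
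$$r_\infty:\mathcal{R}^\ast\longrightarrow H^\ast(S(V)).$$

Next, the identity of $G$ defines a morphism $\kk_{\tL}\rightarrow\mu(G,G)$. It is an isomorphism over $U_+$ by Lemma \ref{lem_boundary}. Both sides have locally constant cohomology, so it is an isomorphism everywhere. The functor $\mu(G,\cdot)$ therefore induces a ring homomorphism
$$r_\Lambda:\mathcal{R}^\ast\longrightarrow\Ext^\ast(\kk_{\tL},\kk_{\tL})=H^\ast(\tL).$$
By naturality, $r_\Lambda$ is also the map induced on cohomology by the morphism of Theorem \ref{thm_muhom} $(ii.)$. Indeed, both maps send $a:G\rightarrow G[i]$ to the image of the identity section under $\mu(G,a)$.

\bigskip
\textit{The homomorphism $r_\Lambda$ is injective:}

Put $\mathcal{A}:=R\rho_\ast\RHom(G,G)$, so that $\mathcal{R}^\ast=H^\ast(S^2;\mathcal{A})$. For a small disk $U\subset S^2$ and $b\in U$, Theorem \ref{thm_gks} identifies $H^i(U;\mathcal{A})$ with $\Ext^i(G_b,G_b)$, where $G_b$ is the restriction to the fiber. Hence the cohomology sheaves of $\mathcal{A}$ are locally constant, and so constant. At a point of $U_+$ their stalks are $H^i(X)$.

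Let $\rho_\Lambda:\tL\rightarrow S^2$ be the projection. The map $r_\Lambda$ is induced by a morphism $\mathcal{A}\rightarrow R\rho_{\Lambda\ast}\kk_{\tL}$. By Lemma \ref{lem_boundary}, on the stalks at a point of $U_+$ this morphism is the restriction $H^\ast(X)\rightarrow H^\ast(T)$. So we obtain a morphism of Leray spectral sequences whose second page is
$$H^i(S^2)\otimes H^l(X)\longrightarrow H^i(S^2)\otimes H^l(T).$$
This map is injective by Lemma \ref{lem_cobordism}. The spectral sequence on the right degenerates, because $\tL$ is a product. By injectivity the differential $d_2$ vanishes also on the left, and there are no further differentials.

We draw two conclusions. First, the restriction $\mathcal{R}^\ast\rightarrow H^\ast(X)$ to a fiber over $U_+$ is surjective. Second, $r_\Lambda$ is injective on the associated graded spaces of finite filtrations, and hence injective.

\bigskip
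\textit{The contradiction:}

By Lemma \ref{lem_cobordism} and the first conclusion, there is $a\in\mathcal{R}^2$ such that $r_\infty(a)$ is nonzero on a fiber of $S(V)$. By \eqref{eqn_even} we have $r_\Lambda(a^2)=r_\Lambda(a)^2=0$. So $a^2=0$ by the second conclusion. But then $r_\infty(a)^2=0$, which contradicts \eqref{eqn_odd}.
\end{proof}

\begin{rem}
For a round circle centered on the axis and perpendicular to it, the full rotation is a constant loop. In this case $\tL$ is a nontrivial torus bundle. This is possible because the longitude is trivial in $\pi$.
\end{rem}

\section{Higher spheres}

\begin{lemma}\label{lem_higher}
For every link $K$ and every $m\geq2$, the map $SO(3)\rightarrow\Leg$, $R\mapsto R\Lambda_K$, is injective on $\pi_m$.
\end{lemma}
\begin{proof}
Let $\alpha:S^m\rightarrow SO(3)$, and suppose that the family $\alpha(s)\Lambda_K$ extends over the disk $D^{m+1}$. The total space of the extension is a trivial bundle whose fiber is a union of tori. For $(q_0,p_0)\in\Lambda_K$, the map $s\mapsto\alpha(s)(q_0,p_0)$ is a section of this bundle over the boundary. It extends over $D^{m+1}$, because $\pi_m(T^2)=0$. After projecting $S^\ast\R^3$ to $S^2$, we see that $s\mapsto\alpha(s)p_0$ is null-homotopic. The map $SO(3)\rightarrow S^2$ is a circle bundle, and so it is injective on $\pi_m$. Hence $\alpha$ is null-homotopic.
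\end{proof}

\chapter{Proofs of the main results}
We first prove Theorem \ref{thm_main} for non-split links and then pass to split links. In the last section we compare Legendrian loops with smooth ones.

\section{Non-split links}

\begin{proof}[Proof of Theorem \ref{thm_main} for non-split $K$]
Assume first that $K$ is not the unknot. For $m\geq2$, the orbit map $o$ is surjective on $\pi_m$ by Lemma \ref{lem_space}, and $c\circ o$ is injective on $\pi_m$ by Lemma \ref{lem_higher}. Hence $c_\ast$ is injective. Now let $x\in\pi_1(\Lk,K)$ with $c_\ast x=1$. By Lemmata \ref{lem_monodromy} and \ref{lem_space}, $x$ is trivial or is the class of $(R_tK)_t$. The second possibility is excluded by Theorem \ref{thm_rotation}.

Now let $K$ be the unknot. By Theorem \ref{thm_classical} $(i.)$, its component in $\Lk$ is homotopy equivalent to the space $\R P^2$ of unit circles centered at the origin. We may assume that $K$ is such a circle.
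\begin{itemize}
\item The nontrivial element of $\pi_1(\R P^2)$ turns the circle over. Its monodromy on $\pi=\Z$ is $-1$, so Lemma \ref{lem_monodromy} applies.
\item The element $d\in\Z=\pi_2(\R P^2)$ is a family of circles whose total space is a circle bundle over $S^2$ of Euler number $\pm2d$. If its conormal lift is null-homotopic, then the bundle of conormal tori has a section. This projects to a section of the circle bundle, and so $d=0$.
\item For $m\geq3$, the orbit map $SO(3)\rightarrow\R P^2$ is surjective on $\pi_m$, so Lemma \ref{lem_higher} applies.\qedhere
\end{itemize}
\end{proof}

\section{Split links}
Let $K=K_1\sqcup\dots\sqcup K_n$, where the pieces $K_i$ are non-split and lie in disjoint balls. Then $\pi$ is the free product of the groups $\pi^i$ of the pieces. The \textbf{Fouxe-Rabinovitch group} is the subgroup of $\Aut(\pi)$ generated by the automorphisms that conjugate one factor by an element of another factor and fix the remaining factors.

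\begin{thm}[Boyd--Bregman \cite{BB}]\label{thm_bb}
There is a decomposition
$$\pi_1(\Lk,K)\cong\Big(FR\rtimes\prod_i\pi_1(\Lk,K_i)\Big)\rtimes P.$$
Here $P$ is the group of permutations of isotopic pieces, the product consists of loops that move each piece inside of its own ball, and $\Mon$ identifies $FR$ with the Fouxe-Rabinovitch group.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_main} for split $K$]
Let $c_\ast x=1$. A contractible loop does not permute the components of $\Lambda_K$. Hence $x=yg$, with $y\in FR$ and $g=(g_1,\dots,g_n)$ in the product. By Lemma \ref{lem_monodromy} we have $\Mon(x)=\mathrm{id}$.

Consider the quotient $\pi\rightarrow\pi^i$ that kills the other factors. Every generator of the Fouxe-Rabinovitch group induces the identity on this quotient, and $\Mon(g)$ induces $\Mon(g_i)$. So $\Mon(g_i)=\mathrm{id}$ for all $i$. Thus $\Mon(g)=\mathrm{id}$, then $\Mon(y)=\mathrm{id}$, and finally $y=1$.

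It remains to treat $x=g$. In a null-homotopy of $c(g)$ we discard all components that do not belong to $K_i$. What remains is a null-homotopy of $c(g_i)$. Since $K_i$ is non-split, $g_i=1$.
\end{proof}

\section{Smooth loops}

\begin{lemma}\label{lem_solvable}
The fundamental group of $\Emb(T^2,S^\ast\R^3)$ is solvable at every base point.
\end{lemma}
\begin{proof}
Let us call a space \textit{good} if its fundamental group is solvable at every base point. Iterated loop spaces are good. By the long exact sequence, the total space of a fibration with good base and good fibers is good, and so is any homotopy fiber of a map from a good space. By induction over the cells, the following holds for a fibration with good fibers over a finite CW pair: the space of sections that are prescribed on the subcomplex is good.

Put $M:=S^\ast\R^3$, which is a simply connected $5$-manifold. Since the codimension is $3$, the map from $\Emb(T^2,M)$ to the $l$-th stage $T_l$ of its Taylor tower is an isomorphism on $\pi_1$ for $l$ large \cite{GW,GK}. We use the description of the stages from \cite{Wei}. The stage $T_1$ is a space of sections over $T^2$. Its fiber is the space of $2$-frames in $TM$, which is simply connected. For $l\geq2$, a nonempty homotopy fiber of $T_l\rightarrow T_{l-1}$ is a space of sections over the configuration space of $l$ unordered points in $T^2$, prescribed near the fat diagonal. This pair has the homotopy type of a finite CW pair. The fiber is the total homotopy fiber of a cube of ordered configuration spaces of $M$. These are simply connected, so the fiber is good. Hence every $T_l$ is good.
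\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_smooth}]
Ad $(i.)$: The full rotation has order two, by Theorem \ref{thm_rotation} and because $\pi_1(SO(3))=\Z_2$. The conormal tori of any two knots are smoothly isotopic, see \cite[Section 1.1]{ENS}. Rotating such an isotopy shows that the full rotation of $\Lambda_K$ is freely homotopic in $\Sm$ to the full rotation of the conormal torus of a round circle. For a circle centered on the axis and perpendicular to it, this loop is constant.

Ad $(ii.)$: A Seifert surface of $K$ of minimal genus is incompressible and is not a disk. So $\pi$ contains elements $u,v$ that generate a free group of rank two. Pushing the point $\infty$ along $u$ and $v$ gives diffeomorphisms $f_u,f_v\in\mathcal{D}$ that are the identity near $K$. Up to inversion, they act on $\pi$ as the conjugations by $u$ and $v$. These two conjugations generate a free group of rank two, since $\langle u,v\rangle$ has trivial center.

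Join $f_u$ and $f_v$ to the identity by paths in $\mathcal{D}$. Applying these paths to $K$ gives loops $x_u,x_v\in\pi_1(\Lk,K)$. Their monodromies generate a free group of rank two. Hence $x_u$ and $x_v$ generate a free group $\mathbb{F}$ of rank two, and by Theorem \ref{thm_main} this group injects into $\pi_1(\Leg,\Lambda_K)$.

The lifts of $f_u$ and $f_v$ to $S^\ast\R^3$ fix $\Lambda_K$ pointwise. So the loops $c(x_u)$ and $c(x_v)$ lift to loops in $\Emb(T^2,S^\ast\R^3)$. By Lemma \ref{lem_solvable}, the image of $\mathbb{F}$ in $\pi_1(\Sm,\Lambda_K)$ is solvable. Hence the kernel contains the derived subgroup $\mathbb{F}^{(d)}$ for some $d\geq1$, and this is a free group of infinite rank.
\end{proof}

\chapter*{List of Symbols}
\begin{tabular}{cp{0.72\textwidth}}
$\Lk,\Leg,\Sm$ & spaces of links, of Legendrian surfaces and of smooth surfaces\\[0.6ex]
$c,\Lambda_K$ & conormal lift and unit conormal bundle of $K$\\[0.6ex]
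$N,T$ & $\varepsilon$-neighborhood of $K$ and its boundary, the thin torus\\[0.6ex]
$X,E$ & exteriors of $N$ in $\R^3$ and in $S^3$\\[0.6ex]
$\Lambda^{out}_T$ & outward unit conormals of $T$\\[0.6ex]
$\pi,\Mon$ & link group and monodromy\\[0.6ex]
$R_t$ & rotation by the angle $2\pi t$ about the third axis\\[0.6ex]
$\tL$ & total Legendrian of a family\\[0.6ex]
$L_Z$ & extension by zero of a local system $L$ on $Z$\\[0.6ex]
$\mu(G,F)$ & restriction of $\muhom(G,F)$ to the Legendrian
\end{tabular}

\end{document}
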